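\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
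\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\half}{\tfrac{1}{2}}

\begin{document}

\title[Non-vanishing of self-dual central values]{On the non-vanishing of self-dual Rankin--Selberg central values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cuspidal representation $\Pi$ of $\GL_N$ over a number field is expected to have twists by $\GL_m$ with non-zero central $L$-value, for every $m<N$. We prove this for self-dual $\Pi$ and all even $m$ down to about $N/2$, the twist being a self-dual isobaric representation. In particular, an orthogonal $\Pi$ with $N\le 7$, or with $N=8$ and trivial central character, has infinitely many non-vanishing twists by cuspidal representations of $\PGL_2$. The proof starts from one $p$-adic point on a regular nilpotent orbit and uses it to turn a Whittaker coefficient into a cuspidal Bessel period.
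\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a number field with ad\`ele ring $\A$, and let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_N(\A)$. For an isobaric automorphic representation $\tau$ of $\GL_m(\A)$, write $L(s,\Pi\times\tau)$ for the completed Rankin--Selberg $L$-function. Twisting $\tau$ by $|\det|^{it}$ merely shifts $s$, so we require the cuspidal summands of $\tau$ to have central characters of finite order.

\begin{problem}\label{prob}
Given $\Pi$ and $m<N$, show that $L(\half,\Pi\times\tau)\neq0$ for infinitely many $\tau$.
\end{problem}

For $m=1$ this was done by Rohrlich \cite{Roh89} when $N=2$, and over $\Q$ by Luo \cite{Luo05} when $N=3$ and by Radziwi{\l}{\l} and Yang \cite{RY23} when $N=4$. Jiang and Zhang \cite{JZ20b} treated conjugate self-dual $\Pi$ with $N\le4$. For $m=2$ there are the theorems of Li \cite{Li09} for $N=3$ and of Blomer, Li and Miller \cite{BLM19} for $N=4$. In higher rank, the adjacent case $m=N-1$ has been reached under local hypotheses; see \cite{NV21} and \cite{JN21}. We know of no earlier result for general self-dual $\Pi$ with $m=2$ and $N\ge5$, or with $m$ as small as $N/2$ for large $N$.

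Call an isobaric sum $\tau_1\boxplus\dots\boxplus\tau_j$ {\bf orthogonal} (resp.\ {\bf symplectic}) if the $\tau_i$ are distinct self-dual cuspidal representations and every $L(s,\tau_i,\Sym^2)$ (resp.\ $L(s,\tau_i,\wedge^2)$) has a pole at $s=1$. A self-dual cuspidal representation is of exactly one of these two types. We solve Problem \ref{prob} for self-dual $\Pi$ in the following range.

\begin{theorem}\label{main}
Let $\Pi$ be a self-dual cuspidal representation of $\GL_N(\A)$ and let $m\ge2$ be even.
\begin{enumerate}[label=(\roman*)]
\item Suppose $\Pi$ is orthogonal, and either $N\le 2m+3$, or $N=2m+4$ and $\Pi$ has trivial central character. Then $L(\half,\Pi\times\tau)\ne0$ for infinitely many symplectic $\tau$ on $\GL_m(\A)$.
\item Suppose $\Pi$ is symplectic, $m\ge4$ and $N\le 2m$. Then $L(\half,\Pi\times\tau)\neq0$ for infinitely many orthogonal $\tau$ on $\GL_m(\A)$.
\end{enumerate}
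\end{theorem}

No local hypothesis is placed on $\Pi$. A symplectic representation of $\GL_2(\A)$ is the same thing as a cuspidal representation of $\PGL_2(\A)$, so we get:

\begin{corollary}\label{cor}
Let $\Pi$ be an orthogonal cuspidal representation of $\GL_N(\A)$ with $N\le7$, or with $N=8$ and trivial central character. There are infinitely many cuspidal representations $\tau$ of $\PGL_2(\A)$ with $L(\half,\Pi\times\tau)\neq0$.
\end{corollary}

This covers, for instance, the fourth and sixth symmetric powers of a non-CM holomorphic newform with trivial character. We stress what is not proved: Problem \ref{prob} stays open for fixed $m$ and large $N$, and for $m>2$ we do not show that $\tau$ can be taken cuspidal.

Theorem \ref{main} comes from a statement about Fourier coefficients. Let $V$ be a split quadratic space over $K$ of dimension $2r$ or $2r+1$, and $G=\SO(V)$. Write $[A]=A(K)\backslash A(\A)$ for a $K$-group $A$. Take a flag $E_1\subset\dots\subset E_k$ of isotropic subspaces with $\dim E_i=i$, and let $R$ be the unipotent radical of its stabilizer. Take a character $\psi_R$ of $[R]$ in the open orbit of the Levi subgroup $\GL_1^k\times\SO(E_k^\perp/E_k)$. It determines an anisotropic line in $E_k^\perp/E_k$, and it is fixed by $H=\SO(V')$, where $V'$ is the orthogonal complement of that line. We call $(R,\psi_R,H)$ a {\bf Bessel datum of length $k$}. For a cusp form $\varphi$ on $G(\A)$ put
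\[
\cB\varphi(h)=\int_{[R]}\varphi(uh)\overline{\psi_R(u)}\,du,\qquad h\in H(\A).
\]
The {\bf Bessel period} of $\varphi$ and a cusp form on $H(\A)$ is the Petersson product of the latter with $\cB\varphi$; see \cite{GGP12}.

\begin{theorem}\label{bessel}
Let $r\ge3$ and $k=\lfloor r/2\rfloor$, and let $\pi$ be a globally generic cuspidal representation of $G(\A)$. There are a finite place $w$, a sequence of Bessel data of length $k$ with quasi-split groups $H_n$, and globally generic cuspidal representations $\sigma_n$ of $H_n(\A)$, such that the Bessel period is non-zero on $\pi\times\sigma_n$. The groups $H_n(K_w)$ are all isomorphic, and the $\sigma_{n,w}$ are supercuspidal and pairwise non-isomorphic.
\end{theorem}

The passage to Theorem \ref{main} uses the direction of the Gan--Gross--Prasad conjecture proved by Jiang and Zhang \cite{JZ20a}, following Ginzburg, Jiang and Rallis \cite{GJR05}. It therefore rests on Arthur's classification \cite{Art13}. Theorem \ref{bessel} is independent of it.

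A related local question is studied in Tsai's paper \cite{Tsa23}. There the orbits lying under a regular nilpotent orbit of $\Sp_4$ are found by asking which values a quadratic form represents over the local field, and one rational point, tested against the characteristic function of a coset, forces a coefficient to be non-zero. Our argument for an automorphic form has some similar features. At a single place we find a regular nilpotent $X$ and a vector killing the quadratic forms $\langle x,X^ix\rangle$ for $i<2k$, chosen so that $X$ projects to an elliptic element of $\Lie H$. A vector attached to a small coset around a large multiple of $X$ is then followed through a chain of Fourier expansions.

Such vectors go back to Rodier \cite{Rod75} and M\oe glin--Waldspurger \cite{MW87}. The expansions are the root exchanges of Ginzburg, Rallis and Soudry \cite{GRS11}, arranged along a path of gradings as by Gomez, Gourevitch and Sahi \cite{GGS17,GGS21}. Together with the raising of Jiang, Liu and Savin \cite{JLS16}, these tools can show that $\cB\varphi\ne0$ for some datum of length $k$. They do not separate the cuspidal part of $\cB\varphi$ from the Eisenstein part, and this is what $X$ does. Steering global frequencies from one place is an idea of Howe \cite{How81}, and microlocalized vectors are central in \cite{NV21}. For the purely local question of which models a representation has, see Deng \cite{Den26}.

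\section{A nilpotent element}

Fix a basis $e_{\pm1},\dots,e_{\pm r}$ of a split subspace of $V$ with $\langle e_i,e_j\rangle=\delta_{i,-j}$. If $\dim V$ is odd, complete it by a vector $e_0$ orthogonal to the others. Let $Q=\spn(e_1,\dots,e_r)$. Write $\fg=\so(V)$, equipped with the trace form, and for $a,b\in V$ let $a\wedge b\in\fg$ be the map $y\mapsto\langle b,y\rangle a-\langle a,y\rangle b$. Then
\begin{equation}\label{trace}
\Tr(Y(a\wedge b))=2\langle Ya,b\rangle\qquad(Y\in\fg).
\end{equation}
Let $U$ be the maximal unipotent subgroup attached to the flag $\spn(e_1,\dots,e_i)$, $1\le i\le r$. Put $f=\sum_{i=1}^{r-1}e_{i+1}\wedge e_{-i}$. Up to conjugation by a rational diagonal element, every generic character of $[U]$ is given by a regular nilpotent element
\[
f_0=\begin{cases}f+c_0\,e_{-r}\wedge e_{-(r-1)}&\text{if }\dim V=2r,\\ f+c_0\,e_0\wedge e_{-r}&\text{if }\dim V=2r+1,\end{cases}
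\]
with $c_0\in K^\times$. We fix an $f_0$ for which $\pi$ is generic. In the two cases respectively, set
\[
d=r-1\quad\text{or}\quad d=r+1,\qquad\text{and in both cases}\quad m=r+d-1-2k.
\]
Thus $m$ is even, $2\le m\le d$, and $\dim V-2k-1$ is $m+1$ or $m$. Put
\[
p_i=f^ie_{-r}=f_0^ie_{-r}=(-1)^ie_{-(r-i)},\qquad E_i=\spn(p_0,\dots,p_{i-1}).
\]
Let $V^{(i)}$ be the span of the basis vectors $e_j$ with $|j|\le r-i$.

For $\alpha\in\R$, grade $V$ by giving $e_{\pm i}$ the {\bf $\alpha$-weight} $\pm(r+1-2i+\alpha)$ for $i\geq1$, and $e_0$ the $\alpha$-weight $0$. Write $\fg^\alpha_j$ for the induced grading of $\fg$. The $\alpha$-weight of a root vector is its $0$-weight plus $\alpha z$, for an integer $z$ with $|z|\le2$ that we call its {\bf slope}. The element $f$ has slope $0$ and $\alpha$-weight $-2$ for all $\alpha$. Two values of $\alpha$ are special.

For $\alpha=d$ we have $\fg^d_{\ge2}=\Lie U$ and $f_0\in\fg^d_{-2}$.

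For $\alpha_1=r-1-2k\in\{-1,0\}$ we drop $\alpha_1$ from the notation and just say {\bf weight}. All weights are even. The vector $p_i$ has weight $2(k-i)$ and $e_i$ has weight $2(r-k-i)$. In particular no vector has larger weight than $p_0$.

Choose a finite place $w\nmid 2d$ such that $F:=K_w$ contains the $2d$-th roots of unity, and choose $\varpi\in K$ that is a uniformizer at $w$. If $V'$ is a non-degenerate subspace, the {\bf compression} of $Y\in\fg$ to $V'$ is $Y|_{V'}$ followed by the orthogonal projection to $V'$. It is also the orthogonal projection of $Y$ to $\so(V')$.

\begin{lemma}\label{lem:X}
There are $X\in\Ad(U(F))f_0$ and $v=p_k+ce_{r-k}$ with $c\in F^\times$ such that:
\begin{enumerate}[label=(\alph*)]
\item $Xe_i=e_{i+1}$ for $1\le i\le r-2$; $Xp_i\in p_{i+1}+E_{i+1}$ for $0\le i\le k-2$; and $Xp_{k-1}\in v+E_k$. (Spans are taken over $F$.)
\item $X\in\fg_{\ge-2}(F)$.
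\item The compression $B$ of $X$ to $V':=v^\perp\cap V^{(k)}(F)$ has characteristic polynomial $T^{\dim V'-m}(T^m-\varpi^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hensel's lemma the even polynomial $T^{2d}+\varpi T^m-1$ has $2d$ distinct roots in $F$. Picking one root from each pair $\pm\theta$ gives a monic $P\in F[T]$ of degree $d$ with
\[
P(T)P(-T)=(-1)^dT^{2d}+g(T),\qquad g(T):=(-1)^d(\varpi T^m-1).
\]
The vector $e_1$ generates a Jordan block of $f_0$ of size $\ell=r+d$. Comparing $d$-weights, $\langle e_1,f_0^je_1\rangle$ is zero for $j\neq\ell-1$, and is some $\kappa\ne0$ for $j=\ell-1$. We can write $p_0=\lambda f_0^de_1+z_0$, where $\lambda\ne0$ and $z_0\in\ker f_0$ is orthogonal to the block. Indeed $z_0=0$ if $\dim V$ is odd, while otherwise $f_0^de_1=e_r+c_0e_{-r}$ and $z_0=(c_0e_{-r}-e_r)/2c_0$. Put
\[
x=\lambda P(f_0)e_1+z_0.
\]
The number $\langle x,f_0^ix\rangle$ is $\lambda^2\kappa$ times the coefficient of $T^{\ell-1-i}$ in $P(T)P(-T)$, plus $\langle z_0,z_0\rangle$ when $i=0$. The same formula with $T^d$ in place of $P$ computes $\langle p_0,f_0^ip_0\rangle=0$. Subtracting, we get
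\begin{equation}\label{moments}
\sum_{i\ge0}\langle x,f_0^ix\rangle\,T^{-i-1}=\lambda^2\kappa\,g(T)\,T^{-\ell}.
\end{equation}
Since $\ell-1-m=2k$, the number $\langle x,f_0^ix\rangle$ vanishes for $i<2k$ and does not vanish for $i=2k$.

The vector $f_0^ix$ is $p_i$ plus terms of larger $d$-weight, and these lie in $Q^\perp+E_i$. So for $0\le i\le k$ we can subtract from $f_0^ix$ a combination of the $f_0^jx$ with $j<i$ and obtain $y_i\in p_i+Q^\perp$. We have $\langle y_i,y_j\rangle=0$ unless $i=j=k$, and $\langle y_k,y_k\rangle\neq0$. Choose $c$ so that $\langle v,v\rangle=\langle y_k,y_k\rangle$. The map that is the identity on $Q$ and sends $y_0,\dots,y_{k-1},y_k$ to $p_0,\dots,p_{k-1},v$ is an isometry onto its image. By Witt's theorem it extends to an isometry $u$ of $V(F)$. Composing with the reflection in $e_0$ if necessary, we may assume that $u$ acts trivially on $Q^\perp/Q$. Then $u\in U(F)$. Set $X=\Ad(u)f_0$. As $X^ip_0=uf_0^ix$ and $u$ fixes $Q$ pointwise, (a) holds.

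The basis vectors of positive weight are, up to sign, $p_0,\dots,p_{k-1}$ and $e_1,\dots,e_{r-k-1}$, and $v$ has weight $0$. So (a) gives $XV_{\ge j}\subset V_{\ge j-2}$ for $j\ge2$. Taking orthogonal complements gives the same for $j\le 0$. This is (b).

For (c), let $D=\spn(p_0,Xp_0,\dots,X^{2k}p_0)$, and let $D'$ be the span of the first $2k$ of these vectors. By (\ref{moments}), $D$ is non-degenerate of dimension $2k+1$ and $p_0^\perp=D'\oplus D^\perp$. By Cramer's rule, $\det(T-X)\langle p_0,(T-X)^{-1}p_0\rangle$ is, up to a non-zero constant, the determinant of
\[
T-X\colon p_0^\perp\longrightarrow V/Fp_0.
\]
This map takes $D'$ onto $D/Fp_0$ with constant determinant. On the quotients it induces $T-B'$, where $B'$ is the compression of $X$ to $D^\perp$. Since $\det(T-X)=T^{\dim V}$, formula (\ref{moments}) shows that $\det(T-B')$ is proportional to $T^{\dim V-\ell}g(T)$.

Finally $D^\perp\subset(E_k+Fv)^\perp=E_k\oplus V'$, and the projection $D^\perp\to V'$ is an isometry. It preserves the form $\langle a,Xb\rangle$, because $XE_k\subset E_k+Fv$. Hence it carries $B'$ to $B$.
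\end{proof}

We fix such $X$ and $v$. The element $B$ is, up to scaling, of the epipelagic shape of \cite{RY14}. All we need from this is the following.

\begin{lemma}\label{lem:ell}
Let $V''$ be a quadratic space over $F$ with $\dim V''=\dim V'$. Suppose the characteristic polynomial of $B''\in\so(V'')$ is close enough to that of $B$. Then the non-zero eigenvalues of $B''$ have valuation $-1/m$, and $B''$ preserves no non-zero isotropic subspace.
\end{lemma}

\begin{proof}
The polynomial is $T^{\dim V'-m}g''(T)$, where $g''$ is even and close to $T^m-\varpi^{-1}$. The Newton polygon gives the valuations and shows that $g''$ is irreducible. So every irreducible factor is simple and is preserved, up to sign, by $T\mapsto-T$. If $I$ is an isotropic subspace preserved by $B''$, with characteristic polynomial $\chi_I$, then $\chi_I(T)\chi_I(-T)$ divides the characteristic polynomial of $B''$. This forces $I=0$.
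\end{proof}

\section{Test vectors and proof of Theorem \ref{bessel}}

We realize $\pi$ on smooth cusp forms, so that all of $G(\A)$ acts. Fix a non-trivial character $\psi$ of $K\backslash\A$. Let $L\subset\fg(F)$ be the lattice of matrices that are integral in our basis, and put $J_n=\exp(\varpi^nL)$. Throughout, $n$ is a large integer. The symbol $O(\varpi^n)$ denotes an element of an $F$-vector space whose product with $\varpi^{-n}$ is bounded independently of $n$. For rational or ad\`elic elements it refers to the component at $w$.

For $Y\in\fg(F)$ and a large enough constant $C$, the formula
\[
\chi_{n,Y}(\exp W)=\psi_w(\varpi^{-2n}\Tr(YW))
\]
defines a character of $J_{n+C}$. A sequence $\varphi_n\in\pi$ is {\bf concentrated at $Y$} if, for some $C$ independent of $n$, the group $J_{n+C}$ acts on $\varphi_n$ by $\chi_{n,Y}$.

By a {\bf pair} $(\fa,\xi)$ we mean the Lie algebra $\fa$ of a unipotent $K$-subgroup $A\subset G$ together with an element $\xi\in\fg(K)$ orthogonal to $[\fa,\fa]$. It defines a Fourier coefficient
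\[
\cF^n_{\fa,\xi}(\varphi)=\int_{[A]}\varphi(a)\,\psi(-\varpi^{-2n}\Tr(\xi\log a))\,da.
\]
A sequence of pairs $(\fa_n,\xi_n)$ {\bf detects $Y$} if there is a sequence $\varphi_n$ concentrated at $Y$ with $\cF^n_{\fa_n,\xi_n}(\varphi_n)\ne0$ for all large $n$.

\begin{lemma}\label{lem:local}
Let $\varphi_n$ be concentrated at $Y$.
\begin{enumerate}[label=(\alph*)]
\item If $y_n\in G(\A)$ and $y_n=1+O(\varpi^n)$, then $\pi(y_n)\varphi_n$ is concentrated at $Y$.
\item Let $\fa_n\subset\fg(F)$ be Lie algebras of unipotent subgroups and let $\xi_n\in\fg(F)$. Let $l_n$ be linear forms on $\pi$ such that $l_n(\varphi_n)\ne0$ and
\[
l_n\circ\pi(\exp W)=\psi_w(\varpi^{-2n}\Tr(\xi_nW))\,l_n\qquad(W\in\fa_n).
\]
Then $\xi_n-Y\in\fa_n^\perp+O(\varpi^n)$, with an implied constant depending only on $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), $y_n$ normalizes $J_{n+C}$ and changes $\chi_{n,Y}$ to $\chi_{n,\Ad(y_{n,w})Y}$. As $\Ad(y_{n,w})Y=Y+O(\varpi^n)$, the two characters agree once $C$ is enlarged. In (b), comparing the two actions shows that $\varpi^{-2n}(\xi_n-Y)$ annihilates $\fa_n\cap\varpi^{n+C}L$ under $\psi_w\circ\Tr$. That annihilator is $\fa_n^\perp+\varpi^{-n-C}L^\vee$, where $L^\vee$ is the annihilator of $L$.
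\end{proof}

Let $\xi\in\fg_{-2}(F)$ be the component of $X$ of weight $-2$. By Lemma \ref{lem:X},
\[
\xi e_i=e_{i+1}\ \ (1\le i\le r-2),\qquad \xi p_i=p_{i+1}\ \ (0\le i\le k-2),\qquad\xi p_{k-1}=v.
\]

\begin{proposition}\label{prop:graded}
There are $\xi_n\in\fg_{-2}(K)$, with $\xi_n=\xi+O(\varpi^n)$ and $\xi_np_i=p_{i+1}$ for $0\le i\le k-2$, such that $(\fg_{\ge2},\xi_n)$ detects $X$.
\end{proposition}

The rational vector $v_n:=\xi_np_{k-1}=v+O(\varpi^n)$ has weight $0$ and is anisotropic. Put
\[
V'_n=v_n^\perp\cap V^{(k)},\qquad H_n=\SO(V'_n),\qquad\fu_n=\so(V'_n)_{\ge2}.
\]
Put also $\fr_i=p_i\wedge V^{(i+1)}$ and $\fr=\fr_0+\dots+\fr_{k-1}$. Then $\fr$ is the Lie algebra of the unipotent radical $R$ attached to $E_1\subset\dots\subset E_k$. By (\ref{trace}), the character of $[R]$ given by $\varpi^{-2n}\xi_n$ makes a Bessel datum of length $k$ with group $H_n$.

\begin{proposition}\label{prop:bessel}
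The pairs $(\fr+\fu_n,\xi_n)$ detect $X$.
\end{proposition}

We first deduce the theorem, and then prove the two propositions.

\begin{proof}[Proof of Theorem \ref{bessel}]
The space $V_n'$ is spanned by $e_{\pm1},\dots,e_{\pm(r-k-1)}$ and a part of weight $0$ of dimension $1$ or $2$. So $H_n$ is quasi-split and semisimple, and $\fu_n$ is the Lie algebra of a maximal unipotent subgroup.

The character given by $\xi_n$ on $\fu_n$ is generic. Indeed, by (\ref{trace}) its values on the simple root spaces are given by the vectors $\xi_ne_i$ for $i\le r-k-2$ and by the projection of $\xi_ne_{r-k-1}$ to $v_n^\perp$. These converge to $e_{i+1}$ and to the projection of $e_{r-k}$ to $v^\perp$. The last vector is anisotropic, because $e_{r-k}$ is isotropic and $\langle e_{r-k},v\rangle\neq0$.

Take $\varphi_n$ as given by Proposition \ref{prop:bessel}, and let $\Phi_n=\cB\varphi_n$, a function on $[H_n]$. The proposition says that $\Phi_n$ has a non-zero Whittaker coefficient. The group $H_n(F)\cap J_{n+C}$ acts on $\Phi_n$ by $\chi_{n,X}$.

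Consider any smooth representation of $H_n(F)$ and a vector $\Phi$ in it with this transformation law. Suppose that some linear form, invariant under the unipotent radical of a proper parabolic $F$-subgroup of $H_n$, is non-zero on $\Phi$. The proof of Lemma \ref{lem:local}(b) shows that the compression of $X$ to $V'_n$ is within $O(\varpi^n)$ of an element of the Lie algebra of that parabolic subgroup, with a constant independent of the subgroup. But these compressions converge to $B$, so for large $n$ this contradicts Lemma \ref{lem:ell}. Applying this to all conjugates of a parabolic subgroup, we see that the representation generated by $\Phi$ has no non-zero proper Jacquet module.

In particular all constant terms of $\Phi_n$ vanish. The function $\Phi_n$ and its derivatives are bounded, since those of $\varphi_n$ are. So $\Phi_n$ is a smooth vector of $L^2_{\mathrm{cusp}}([H_n])$. Its expansion along a decomposition of this space into irreducibles converges uniformly on compact sets, by the Sobolev inequality. Hence its projection to some irreducible $\sigma_n$ has a non-zero Whittaker coefficient. This $\sigma_n$ is globally generic and has a non-zero Bessel period with $\pi$. The component $\sigma_{n,w}$ contains a $\chi_{n,X}$-eigenvector, so it is supercuspidal by the previous paragraph.

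For large $n$ the ratio $\langle v_n,v_n\rangle/\langle v,v\rangle$ is a square in $F$, so $V'_n(F)\cong V'$. Use such isometries to identify the groups $H_n(F)$. If $\sigma_{n,w}\cong\sigma_{n',w}$, then the eigenvector for $n$ is not orthogonal to some translate of the eigenvector for $n'$. The two characters then agree, after conjugation, on the intersection of their domains. By duality of lattices, the corresponding cosets in $\so(V')$ contain conjugate elements. By Lemma \ref{lem:ell}, the non-zero eigenvalues of these elements have valuations $-2n-1/m$ and $-2n'-1/m$. Thus $n=n'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graded}]
Write $\fn_\alpha=\fg^\alpha_{\ge2}$. We move $\alpha$ from $d$ down to $\alpha_1$, using two lemmas.

\begin{lemma}\label{lem:whit}
The pair $(\fn_d,f_0)$ detects $X$.
\end{lemma}

\begin{lemma}\label{lem:moves}
Suppose that $(\fa,\zeta_n)$ detects $Y$.
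\begin{enumerate}[label=(\alph*)]
\item If $[\fa,\fa]\subset\fa'\subset\fa$ with $\fa'$ defined over $K$, then $(\fa',\zeta_n)$ detects $Y$.
\item If $(\fa'',\zeta_n)$ are pairs with $[\fa'',\fa'']\subset\fa\subset\fa''$, then $(\fa'',\zeta_n+\eta_n)$ detects $Y$ for some $\eta_n\in\fa^\perp(K)$.
\item If $y_n\in G(K)$ normalizes $\fa$ and $y_n=1+O(\varpi^n)$, then $(\fa,\Ad(y_n)\zeta_n)$ detects $Y$.
\end{enumerate}
\end{lemma}

The algebra $\fn_\alpha$ is locally constant in $\alpha$, apart from finitely many values. For small $\epsilon>0$, the algebra $\fn_{\alpha+\epsilon}$ (resp.\ $\fn_{\alpha-\epsilon}$) is obtained from $\fn_\alpha$ by removing the part of $\fg^\alpha_2$ of negative (resp.\ positive) slope. Both contain $[\fn_\alpha,\fn_\alpha]$.

The element $f_0-f$ is orthogonal to $\fn_{d-\epsilon}$, since it pairs only with a simple root space of positive slope. By Lemmas \ref{lem:whit} and \ref{lem:moves}(a), the pair $(\fn_{d-\epsilon},f)$ detects $X$.

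Now let $\alpha_1\le\alpha<d$, and suppose that $(\fn_{\alpha+\epsilon},f)$ detects $X$. By Lemma \ref{lem:moves}(b), so does $(\fn_\alpha,f+\eta_n)$, where $\eta_n$ is rational and may be taken in the part of $\fg^\alpha_{-2}$ of positive slope. As $\fn_\alpha^\perp=\fg^\alpha_{>-2}$, Lemma \ref{lem:local}(b) gives
\begin{equation}\label{freq}
f+\eta_n=(\text{the component of $X$ in }\fg^\alpha_{-2})+O(\varpi^n).
\end{equation}

Assume first that $\alpha>\alpha_1$. By Lemma \ref{lem:X}(b), every component of $X$ of positive slope has $\alpha$-weight larger than $-2$. So $\eta_n=O(\varpi^n)$. We claim that, for $z=1$ and $z=2$, the map
\begin{equation}\label{onto}
\ad f\colon\{\text{slope $z$ part of }\fg^\alpha_0\}\longrightarrow\{\text{slope $z$ part of }\fg^\alpha_{-2}\}
\end{equation}
is surjective. Indeed, $f$ belongs to an $\mathfrak{sl}_2$-triple in $\mathfrak{gl}(Q)\subset\fg$ whose semisimple element defines the $0$-weights, and this triple preserves slopes. The map (\ref{onto}) goes from $0$-weight $j=-\alpha z$ to $0$-weight $j-2$. Both spaces are zero unless $j$ is an integer, and $j<2$ because $\alpha>-1$. For integers $j\le1$, surjectivity is a standard fact about $\mathfrak{sl}_2$-modules.

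Choose right inverses of (\ref{onto}) over $K$. With them we remove from $\eta_n$ first its part of slope $1$ and then its part of slope $2$. This produces $y_n\in G(K)$, preserving $\alpha$-weights, with
\[
y_n=1+O(\varpi^n),\qquad \Ad(y_n)(f+\eta_n)=f.
\]
By Lemma \ref{lem:moves}(c) and (a), the pairs $(\fn_\alpha,f)$ and $(\fn_{\alpha-\epsilon},f)$ detect $X$.

After finitely many such steps we arrive at $\alpha=\alpha_1$. There (\ref{freq}) says that $\xi_n':=f+\eta_n$ equals $\xi+O(\varpi^n)$, and $(\fg_{\ge2},\xi'_n)$ detects $X$. For $0\le i\le k-1$, the rational vector $(\xi_n')^ip_0=p_i+O(\varpi^n)$ has the same positive weight as $p_i$. So there is $y_n=1+O(\varpi^n)$ in $\prod_{j>0}\GL(V_j)(K)\subset G(K)$ taking these vectors to the $p_i$. By Lemma \ref{lem:moves}(c), the elements $\xi_n=\Ad(y_n)\xi_n'$ have the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:whit}]
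This is Rodier's argument. Choose $\varphi\in\pi$ with $\cF^0_{\fn_d,f_0}(\varphi)\neq0$. Let $t_n\in G(K)$ act by $\varpi^{nj}$ on the vectors of $d$-weight $j$, and put $\varphi'_n=\pi(t_n)\varphi$. Since $\Ad(t_n)f_0=\varpi^{-2n}f_0$, we have
\[
\cF^n_{\fn_d,f_0}(\varphi'_n)=\cF^0_{\fn_d,f_0}(\varphi)\ne0.
\]
Factor $J_{n+C}=J^+J^-$, where $J^+$ is its intersection with $U(F)$ and $J^-$ its intersection with the opposite Borel subgroup. The character $\chi_{n,f_0}$ is trivial on $J^-$. Also $t_n^{-1}J^-t_n\subset J_{n+C}$, so $J^-$ fixes $\varphi'_n$ for large $n$. Hence the projection $\varphi_n$ of $\varphi'_n$ to the $\chi_{n,f_0}$-eigenspace of $J_{n+C}$ is obtained by averaging over $J^+$ alone. This averaging does not change the value of $\cF^n_{\fn_d,f_0}$, so $(\fn_d,f_0)$ detects $f_0$.

Write $X=\Ad(u)f_0$ with $u\in U(F)$. The sequence $\pi(u)\varphi_n$ is concentrated at $X$, and translation by $u$ multiplies the Whittaker coefficient by a non-zero scalar.
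\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:moves}]
Let $\varphi_n$ be concentrated at $Y$ with $\cF^n_{\fa,\zeta_n}(\varphi_n)\ne0$.

For (a), the function $a\mapsto\cF^n_{\fa',\zeta_n}(\pi(a)\varphi_n)$ on $A(\A)$ is left invariant under $A(K)$. It is non-zero, since its integral against a character of $[A]$ is $\cF^n_{\fa,\zeta_n}(\varphi_n)$. As $A(K)$ is dense in $A(F)$, it is non-zero at some $a_n=1+O(\varpi^n)$. Now apply Lemma \ref{lem:local}(a).

For (b), Fourier expansion on the compact abelian group $[A''/A]$ writes $\cF^n_{\fa,\zeta_n}(\varphi_n)$ as the sum of the $\cF^n_{\fa'',\zeta_n+\eta}(\varphi_n)$ over $\eta\in(\fa^\perp/\fa''^\perp)(K)$. One of the terms is non-zero.

For (c), we have $\cF^n_{\fa,\Ad(y_n)\zeta_n}(\pi(y_n)\varphi_n)=\cF^n_{\fa,\zeta_n}(\varphi_n)$, and Lemma \ref{lem:local}(a) applies again.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bessel}]
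Put $x_i=p_i$ for $i<k$ and $x_k=v_n$, so that $\xi_nx_i=x_{i+1}$ for $i<k$. For $0\le i\le k$ let
\[
\fm_i=\{W\in\so(V^{(i)})_{\ge2}\;|\;Wx_i=0\},\qquad\fb_i=\fr_0+\dots+\fr_{i-1}+\fm_i.
\]
By (\ref{trace}), $\xi_n$ is given on $\fr_j$ by the vector $x_{j+1}$. For $j<i$ this vector is killed by $\fr_{j+1},\dots,\fr_{i-1}$ and by $\fm_i$. Also $[\fm_i,\fm_i]\subset\fg_{\ge4}$. So $(\fb_i,\xi_n)$ is a pair. We have $\fb_0=\fg_{\ge2}$, because $p_0$ has maximal weight, and $\fb_k=\fr+\fu_n$. By Proposition \ref{prop:graded} it is enough to show, for $0\le i<k$, that if $(\fb_i,\xi_n)$ detects $X$ then so does $(\fb_{i+1},\xi_n)$.

Let $M$ be the unipotent group with Lie algebra $\so(V^{(i+1)})_{\ge2}$. Then
\[
\fb_i=\fa\rtimes\Lie M,\qquad\text{where}\quad\fa=\fr_0+\dots+\fr_{i-1}+(\fr_i)_{\ge2}.
\]
Let $s=2(k-i-1)\ge0$ be the weight of $x_{i+1}$, and let $I$ be the part of $V^{(i+1)}$ of weight larger than $s$. The extensions of the character $\xi_n$ from $\fa$ to $\fr_0+\dots+\fr_i$ are given on $\fr_i$ by the vectors $x_{i+1}+b$ with $b\in I$.

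The group $M$ permutes these vectors, and the stabilizer $M'$ of $x_{i+1}$ has Lie algebra $\fm_{i+1}$. The action is transitive. To see this, choose a rational $x^*\in V^{(i+1)}$ of weight $-s$, bounded in $n$, with $\langle x^*,x_{i+1}\rangle=1$. For $b\in I$, comparing weights shows that $b$ is orthogonal to $b$, $x^*$ and $x_{i+1}$. Hence $y(b):=\exp(b\wedge x^*)\in M$ satisfies $y(b)^{\pm1}x_{i+1}=x_{i+1}\pm b$.

Expand the coefficient attached to $\fa$ along $\fr_i/(\fr_i)_{\geq2}$, and unfold the resulting sum over $M'(K)\backslash M(K)$ against the integral over $[M]$. The Fourier series converges absolutely and locally uniformly, and we obtain
\[
\cF^n_{\fb_i,\xi_n}(\varphi)=\int_{M'(\A)\backslash M(\A)}\cF^n_{\fb_{i+1},\xi_n}(\pi(y)\varphi)\,\psi(-\varpi^{-2n}\Tr(\xi_n\log y))\,dy.
\]
Let $\varphi_n$ be concentrated at $X$ with $\cF^n_{\fb_i,\xi_n}(\varphi_n)\neq0$. There is then $b_n\in I(\A)$ such that the linear form
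\[
l_n=\cF^n_{\fb_{i+1},\xi_n}\circ\pi(y(b_n))
\]
is non-zero on $\varphi_n$. Under $\exp\fr_i(F)$, the form $l_n$ transforms by the character attached to the vector $x_{i+1}-b_{n,w}$. By Lemma \ref{lem:X}(a), the element $X$ is given on $\fr_i$ by the vector $x_{i+1}+O(\varpi^n)$. Lemma \ref{lem:local}(b) now gives $b_n=O(\varpi^n)$. So $\pi(y(b_n))\varphi_n$ is concentrated at $X$ by Lemma \ref{lem:local}(a), and $(\fb_{i+1},\xi_n)$ detects $X$.
\end{proof}

\begin{remark}
The bound on $k$ comes from (\ref{onto}). For even $r$ and $\alpha=-1$, the map on the slope $2$ part has a cokernel, so the frequency can no longer be conjugated back to $f$. Going further would require another way to produce rational solutions of the equations $\langle x,X^ix\rangle=0$.
\end{remark}

\section{Central values}

We quote three results about quasi-split special orthogonal groups over $K$.

\begin{enumerate}[label=(\Alph*)]
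\item A globally generic cuspidal representation of the split $\SO_{2j+1}$ has a functorial transfer to $\GL_{2j}$, and the transfer is symplectic. For a quasi-split $\SO_{2j}$ the same holds, with an orthogonal transfer \cite{CKPSS04,CPSS11}. Such a representation thus has a generic Arthur parameter, namely its transfer. Each of its local components lies in a finite packet determined by the local component of the transfer \cite[\S1.5]{Art13}.
\item Every symplectic representation of $\GL_{2j}(\A)$ is the transfer of a globally generic cuspidal representation of the split $\SO_{2j+1}$. Every orthogonal one with trivial central character is the transfer of a globally generic cuspidal representation of the split $\SO_{2j}$ \cite{GRS11,CKPSS04}.
\item Let $(R,\psi_R,H)$ be a Bessel datum for $G$. Let $\pi$ and $\sigma$ be cuspidal representations of $G(\A)$ and $H(\A)$ with generic Arthur parameters $\Sigma$ and $\tau$. If the Bessel period is non-zero on $\pi\times\sigma$, then $L(\half,\Sigma\times\tau)\neq0$ \cite[Thm.~5.7]{JZ20a}.
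\end{enumerate}

\begin{proposition}\label{prop:iso}
Let $m\ge2$ be even, and let $\Sigma=\Pi_1\boxplus\dots\boxplus\Pi_j$ be either
\begin{enumerate}[label=(\roman*)]
\item orthogonal with trivial central character, of degree $2m+2$ or $2m+4$; or
\item symplectic of degree $2m$, with $m\ge4$.
\end{enumerate}
There are infinitely many $\tau$ on $\GL_m(\A)$, of the type opposite to that of $\Sigma$, such that $L(\half,\Pi_i\times\tau)\ne0$ for all $i$.
\end{proposition}

\begin{proof}
Let $2r$ be the degree of $\Sigma$, so that $r\ge3$. By (B), $\Sigma$ is the transfer of a globally generic cuspidal representation $\pi$ of $\SO(V)$, where $\dim V=2r$ in case (i) and $\dim V=2r+1$ in case (ii). In both cases the integer $m$ of Section 2 is the given one. Theorem \ref{bessel} provides representations $\sigma_n$ of the split $\SO_{m+1}$ in case (i), and of quasi-split groups $\SO_m$ in case (ii).

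Let $\tau_n$ be their transfers. The $\sigma_{n,w}$ are pairwise non-isomorphic, so by (A) there are infinitely many distinct $\tau_n$. By (C), the product $\prod_iL(\half,\Pi_i\times\tau_n)$ is non-zero. Each factor is holomorphic at $s=\half$, so none of them vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We add summands to $\Pi$ until Proposition \ref{prop:iso} applies. In case (ii), add $m-N/2$ distinct cuspidal representations of $\PGL_2(\A)$, all different from $\Pi$.

In case (i), let $\omega$ be the central character of $\Pi$, so that $\omega^2=1$. If $\omega=1$ and $N$ is $2m+2$ or $2m+4$, there is nothing to add. If $N=2m+3$, add $\omega$. If $N=2m+2$ and $\omega\ne1$, add $\omega$ and the trivial character. If $N\le2m+1$, put $j=2m+4-N\ge3$. Choose quadratic characters $\chi_1,\dots,\chi_{j-1}$ that are independent modulo $\{1,\omega\}$, and add them together with $\omega\chi_1\cdots\chi_{j-1}$. These $j$ characters are distinct and differ from $\omega$, hence also from $\Pi$, and their product is $\omega$.
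\end{proof}

\begin{remark}
Proposition \ref{prop:iso} is a statement of simultaneous non-vanishing. For example, let $\chi_1,\dots,\chi_8$ be distinct Hecke characters of order at most $2$ with trivial product, such as the characters of a triquadratic extension of $K$. Taking $m=2$, we find infinitely many cuspidal representations $\tau$ of $\PGL_2(\A)$ for which all eight values $L(\half,\tau\otimes\chi_i)$ are non-zero.
\end{remark}

\end{document}
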